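# Non-redundancy determines the compressibility of coloring and constraint satisfaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tight kernel bounds for coloring and constraint satisfaction have mostly been proved one family of problems at a time. We prove a general theorem that covers every NP-hard Boolean CSP and every CSP containing disequality on at least three values. Unless NP ⊆ coNP/poly, no kernel is polynomially smaller than the *non-redundancy* of the language. This bound is attained, up to logarithmic factors, in the deterministic oracle model of Dell and van Melkebeek.

We also decide, for every $q\ge3$ and every hereditary class $\mathcal F$ closed under disjoint union, whether $q$-Coloring on $\mathcal F+k\mathrm v$ graphs has a polynomial kernel. Finally, for components of at most $t$ vertices we show that the optimal kernel exponent is $(q-2)t+1$. The theorem of Haviv and Rabinovich is the case $t=2$.

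## 1. Introduction

### 1.1 Definitions

A *language* $\Gamma$ is a finite set of relations on a finite domain $D$, where $|D|\ge2$. An instance of CSP($\Gamma$) consists of $n$ variables and a set of constraints. Each constraint applies a relation of $\Gamma$ to a tuple of variables.

An instance is *non-redundant* if, for each of its constraints, some assignment violates that constraint and satisfies all the others. Following Bessiere, Carbonnel and Katsirelos [1], let $\mathrm{NRD}_\Gamma(n)$ be the largest number of constraints in a non-redundant instance on $n$ variables.

A *polymorphism* of $\Gamma$ is a map $D^j\to D$ that preserves every relation of $\Gamma$ when applied coordinatewise. Call $\Gamma$ a *projective core* if every polymorphism has the form $(x_1,\dots,x_j)\mapsto\pi(x_i)$ for a permutation $\pi$ of $D$. The following are classical examples.

* Every Boolean language outside Schaefer's tractable classes, by Post's classification of clones. If P ≠ NP, these are exactly the NP-hard Boolean languages.
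* Every language containing $\ne$ with $|D|\ge3$, since the polymorphisms of $K_{|D|}$ already have this form [11].

A *compression* is a polynomial-time many-one reduction to an arbitrary problem. Its size is the bit length of its output. Every kernel is a compression.

In an *oracle protocol* [6], or *protocol* for short, a deterministic polynomial-time player, Alice, holds the input and must decide it. She talks to an unbounded player, Bob, whose replies depend only on the bits she has sent. The *cost* is the number of bits Alice sends. A compression of size $f$ gives a protocol of cost $O(f+1)$. Hence **lower bounds for protocols are also lower bounds for kernels and compressions**.

### 1.2 Previous results

**Constraint satisfaction.** Dell and van Melkebeek [6] showed that, for $d\ge3$, $d$-SAT has no protocol of cost $O(n^{d-\varepsilon})$ unless NP ⊆ coNP/poly. Algebraic kernels were developed by Jansen and Pieterse [15] and by Lagerkvist and Wahlström [16]. Chen, Jansen and Pieterse [5] settled the NP-hard Boolean languages of arity at most three, and characterized those with no nontrivial sparsification.

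Carbonnel [4] related non-redundancy to kernelization at the largest possible exponent. Brakensiek and Guruswami [2] showed that non-redundancy determines the size of approximate sparsifiers up to polylogarithmic factors. Every rational number at least 1 is a non-redundancy exponent [3].

Non-redundancy plainly limits algorithms that preserve all solutions. To my knowledge, it was not known to limit arbitrary kernels, which need only preserve satisfiability.

**Coloring.** An instance of $q$-Coloring on $\mathcal F+k\mathrm v$ graphs is a graph $G$ with a set $X$ of $k$ vertices such that $G-X\in\mathcal F$. A *minimal list obstruction* is a graph with lists from $[q]$ that is not list-colorable, but becomes so when any vertex is deleted.

Jansen and Kratsch [13] gave kernels with $O(k^{qt})$ vertices when the minimal list obstructions in $\mathcal F$ have at most $t$ vertices. They also proved a partial converse, using obstructions with fewer colors. The optimal exponent is $q-1$ for edgeless graphs [13, 14], and $2q-3$ for graphs of maximum degree one [17, 12]. I also recall a later preprint of Haviv on constrained coloring that settles disjoint unions of cliques.

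Attributions beyond the source paper [12] are from memory.

### 1.3 New results

**Theorem 1 (main theorem).** Let $\Gamma$ be a language.

**(a)** CSP($\Gamma$) has a protocol of cost $O((\mathrm{NRD}_\Gamma(n)+1)\log^2 n)$.

**(b)** If $\Gamma$ is a projective core and $\varepsilon>0$, then CSP($\Gamma$) has no protocol of cost $O(\mathrm{NRD}_\Gamma(n)/n^{\varepsilon})$, and so no kernel of that size, unless NP ⊆ coNP/poly.

For these languages, every lower bound on non-redundancy is therefore a kernel lower bound, even if its proof is nonconstructive. Moreover, no technique that also applies to protocols, such as OR-composition, can prove a polynomially stronger bound.

For coloring we need one more notion. A *ban* on a graph $H$ is a pair $(v,a)\in V(H)\times[q]$. A coloring *violates* this ban if it gives $v$ the color $a$. A set of bans *blocks* $H$ if every proper $q$-coloring of $H$ violates one of them. Define
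$$h_q(\mathcal F)=\sup\{|B| : B\text{ is an inclusion-minimal blocking set of some }H\in\mathcal F\}.$$

Let $\mathrm{Ext}(G,X)$ be the set of colorings of $X$ that extend to proper $q$-colorings of $G$. Let $J(k)$ be the binary logarithm of the number of distinct sets $\mathrm{Ext}(G,[k])$ with $G-[k]\in\mathcal F$.

Call $\mathcal F$ *admissible* if it contains $K_1$ and is closed under induced subgraphs and disjoint unions. The lower bounds in the next two theorems assume NP ⊄ coNP/poly.

**Theorem 2 (dichotomy).** Let $q\ge3$, let $\mathcal F$ be admissible, and put $h=h_q(\mathcal F)$. Consider $q$-Coloring on $\mathcal F+k\mathrm v$ graphs.

**(a)** If $h=\infty$, the problem has no polynomial kernel or compression.

**(b)** If $h<\infty$, it has a kernel with $O(k^h)$ vertices and edges. It also has a protocol of cost $O(J(k)\log k)$, and no protocol of cost $O(J(k)/k^\varepsilon)$ for any $\varepsilon>0$.

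The condition $h<\infty$ is strictly weaker than the condition of Jansen and Kratsch, as Section 7 shows.

**Theorem 3 (explicit optimal kernels).** Let $q\ge3$, and let $\mathcal F$ be an admissible class whose minimal list obstructions have at most $t$ vertices. Put $\Delta=(q-2)t+1$. Then $q$-Coloring on $\mathcal F+k\mathrm v$ graphs has a kernel with $O(k^\Delta)$ vertices and edges, and thus $O(k^\Delta\log k)$ bits. If $\mathcal F$ contains the $t$-vertex path, there is no compression of size $O(k^{\Delta-\varepsilon})$ for any $\varepsilon>0$.

In particular, $\Delta$ is the exact exponent for graphs whose components have at most $t$ vertices.

**What is not proved.** The upper bound in Theorem 1(a), and hence the bound $O(J(k)\log k)$, is interactive. I do not prove that ordinary kernels of these sizes always exist. All the lower bounds, the polynomial-kernel dichotomy and Theorem 3 do hold for ordinary kernels.

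## 2. Preliminaries

Besides Ramsey's theorem and the examples of projective cores above, we use two published results.

**Gilmer's theorem [10].** If a finite union-closed family of finite sets has a nonempty member, then some element belongs to at least $1/100$ of its members.

**The definability theorem [9].** Every nonempty relation preserved by all polymorphisms of $\Gamma$ can be defined by an existentially quantified conjunction of $\Gamma$-constraints and equalities.

Fix $\Gamma$, and let $r$ be its maximum arity. Let $U$ be the set of all possible constraints on $n$ given variables, so $|U|=O(n^r)$. Write $\mathrm{Sol}(S)$ for the solution set of $S\subseteq U$, and put
$$I(n)=\log_2|\{\mathrm{Sol}(S):S\subseteq U\}|.$$

**Lemma 4.**

1. $\mathrm{NRD}(n)\le I(n)\le \mathrm{NRD}(n)\log_2(|U|+1)$.
2. $\mathrm{NRD}(Kn)\le(2K)^r\,\mathrm{NRD}(n)$ for all integers $K\ge1$ and $n\ge2r$.
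3. If $\Gamma$ is a projective core, then $\mathrm{NRD}(n)\ge\lfloor n/r\rfloor$.

*Proof.* (1) The subsets of a non-redundant instance have distinct solution sets. Conversely, every instance has a non-redundant subinstance with the same solutions.

(2) Take a non-redundant instance on $Kn$ variables, and keep the constraints that lie inside a random set of $n$ variables. The result is non-redundant. Each constraint survives with probability at least $((n-r)/(Kn))^r\ge(2K)^{-r}$.

(3) Some relation is neither empty nor full, since otherwise constant maps would be polymorphisms. Apply that relation to disjoint tuples of distinct variables. ∎

## 3. Proof of Theorem 1(a)

We give a protocol of cost $O((I(n)+1)\log n)$, which suffices by Lemma 4. Gilmer's method was first applied to non-redundancy in [2], for a different purpose.

For an assignment $\sigma$, let $V(\sigma)\subseteq U$ be the set of constraints it violates. Let $\mathcal O$ consist of all unions of sets $V(\sigma)$, including the empty union. Every $O\in\mathcal O$ satisfies
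$$O=\bigcup_{\sigma\in\mathrm{Sol}(U\setminus O)}V(\sigma).$$
So $O$ is determined by $\mathrm{Sol}(U\setminus O)$, and therefore $|\mathcal O|\le2^{I(n)}$.

For $A,T\subseteq U$, define
$$\mathcal O(A,T)=\{O\cap T: O\in\mathcal O,\ O\cap A=\emptyset\}.$$
This family is union-closed and contains $\emptyset$. Its size does not increase when $T$ shrinks.

Alice holds an instance $S\subseteq U$ and first sends $n$. The players maintain sets $A$ and $T$ with
$$A\subseteq S\subseteq A\cup T.$$
Initially $A=\emptyset$ and $T=U$. Each round proceeds as follows.

1. Bob sets $T_1=T$. As long as $\mathcal O(A,T_j)\ne\{\emptyset\}$, he uses Gilmer's theorem to choose $e_j\in T_j$ lying in at least $1/100$ of the members of $\mathcal O(A,T_j)$, and sets $T_{j+1}=T_j\setminus\{e_j\}$. He sends the whole resulting list $e_1,\dots,e_p$.
2. If no listed constraint is in $S$, Alice says so. Bob tells her whether $A$ is satisfiable, and she outputs that answer.
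3. Otherwise Alice sends the least $j$ with $e_j\in S$. The players replace $(A,T)$ by $(A\cup\{e_j\},T_{j+1})$.

Step 3 preserves the invariant because $e_1,\dots,e_{j-1}\notin S$.

**Correctness.** When the protocol stops, $S\subseteq A\cup T_{p+1}$ and $\mathcal O(A,T_{p+1})=\{\emptyset\}$. If $\sigma$ satisfies $A$, then $V(\sigma)\cap T_{p+1}$ belongs to this family and is therefore empty. So $\sigma$ satisfies $S$. Since $A\subseteq S$, we get $\mathrm{Sol}(A)=\mathrm{Sol}(S)$.

**Cost.** After step 3, the new family consists exactly of the members of $\mathcal O(A,T_j)$ that avoid $e_j$. Its size is at most
$$0.99\,|\mathcal O(A,T_j)|\le0.99\,|\mathcal O(A,T)|.$$
The family is never empty, so step 3 occurs at most $70\,I(n)$ times. In each round Alice sends $O(\log n)$ bits and works in polynomial time. ∎

## 4. Proof of Theorem 1(b)

The idea is to use a non-redundant instance as a read-only memory with one cell for each constraint. An assignment that violates a constraint certifies that this constraint was not imposed. This lets a solution read stored bits.

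The difficulty is that a read is reliable only at a valid address, meaning a constraint of the non-redundant instance. That instance may have no short description, so a small circuit cannot be expected to test validity. We therefore store the valid addresses in the memory itself, as a binary tree, and allow a cell to be reached only by following pointers from the root.

Fix a projective core $\Gamma$ and an NP-complete set $L\subseteq\{0,1\}^*$.

**Lemma 5 (composition).** There is an integer $C=C(\Gamma,L)$ with the following property. Fix any integer $\kappa\ge1$. For sufficiently large $s$, put
$$n=s^\kappa,\qquad m=\mathrm{NRD}(n)-1.$$
Given $x_1,\dots,x_m\in\{0,1\}^s$, one can construct an instance of CSP($\Gamma$) on exactly $s^Cn$ variables that is satisfiable if and only if some $x_i\in L$. The construction takes time polynomial in $s$, using polynomial advice that depends only on $s$.

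*Proof.* The advice is a non-redundant instance $\{e_0,e_1,\dots,e_m\}$ on $n$ variables. Let $\sigma_i$ be an assignment that violates $e_i$ and satisfies the other constraints. In particular, $\sigma_0$ satisfies $e_1,\dots,e_m$.

**Records.** Every constraint has a *name* of $\ell=O(\log n)$ bits, which lists its relation and its variables. For $1\le i\le m$, define the record
$$R_i=\big(x_i,\ \mathrm{name}(e_{2i}),\ \mathrm{name}(e_{2i+1})\big),$$
where an index larger than $m$ is replaced by $i$. Each record has $b=s+2\ell$ bits. Put $\lambda=\lfloor\log_2m\rfloor$.

**Memory.** For each $p\in\{0,\dots,\lambda\}$, $j\in[b]$ and $\beta\in\{0,1\}$, create a fresh copy $Y_{p,j,\beta}$ of the $n$ variables. On this copy impose the constraints
$$\{e_i: 1\le i\le m,\ R_i[j]\ne\beta\}.\tag{1}$$

**Checker.** Introduce Boolean variables for names $a_0,\dots,a_\lambda$, for $b$-bit strings $w_0,\dots,w_\lambda$, and for an NP witness. Require the following.

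* **(C1)** $a_0=\mathrm{name}(e_1)$. Each $a_{p+1}$ equals $a_p$ or one of the two names in $w_p$.
* **(C2)** For all $p$ and $j$, the string $a_p$ names a constraint that is violated by the assignment on $Y_{p,j,w_p[j]}$.
* **(C3)** The witness proves that the first field of $w_\lambda$ belongs to $L$.

*Soundness.* Consider an assignment satisfying (1) and (C1)–(C3). Suppose that $a_p=\mathrm{name}(e_i)$ with $1\le i\le m$. By (C2), $e_i$ is violated on $Y_{p,j,w_p[j]}$, so it was not imposed there. By (1), $R_i[j]=w_p[j]$. This holds for every $j$, so $w_p=R_i$. By (C1), $a_{p+1}$ again names one of $e_1,\dots,e_m$.

By induction on $p$, $w_\lambda=R_i$ for some $i$. Then (C3) gives $x_i\in L$.

*Completeness.* Suppose that $x_i\in L$. Follow the path from $1$ to $i$ in the binary tree, and then remain at $i$. This gives indices $i_0=1,\dots,i_\lambda=i$. Set $a_p=\mathrm{name}(e_{i_p})$ and $w_p=R_{i_p}$.

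Assign $\sigma_{i_p}$ to $Y_{p,j,\beta}$ when $\beta=R_{i_p}[j]$, and assign $\sigma_0$ otherwise. In the first case $e_{i_p}$ was not imposed on that copy. Hence (1) holds in both cases. With a witness for $x_i$, conditions (C1)–(C3) also hold.

**Size of the checker.** Evaluating a named constraint on one copy requires at most $r$ lookups in a table of $n$ values. This takes $O(n\log n)$ Boolean gates. There are $2b(\lambda+1)$ copies, and $\log n\le s$ for large $s$. So (C1)–(C3) are checked by a NAND circuit of size $n\,s^{O(1)}$, with an exponent independent of $\kappa$. The constraints (1) are imposed directly and need no further variables.

**Expressing the checker in $\Gamma$.** Write $D=\{d_1,\dots,d_{|D|}\}$, and use two elements of $D$ as truth values. With one variable per gate, the checker can be expressed by four fixed nonempty relations:

* the graph of a binary encoding of $D$;
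* the graph of NAND;
* the unary relation "is a truth value";
* the unary relation "is true".

For each such relation $P$, put
$$P^*=\{(\pi(d_1),\dots,\pi(d_{|D|}),\pi(\mathbf u)):\pi\in\mathrm{Aut}(\Gamma),\ \mathbf u\in P\}.$$
Every polymorphism of $\Gamma$ is an automorphism applied to one coordinate, so it preserves $P^*$. By the definability theorem, $P^*$ has a definition over $\Gamma$ of constant size.

Introduce one global tuple $\mathbf z$ of $|D|$ variables. Replace each constraint $P(\mathbf v)$ by the definition of $P^*(\mathbf z,\mathbf v)$, using fresh auxiliary variables.

A solution of the old system extends to the new one with $\mathbf z=(d_1,\dots,d_{|D|})$. Conversely, in a solution of the new system, $\mathbf z$ determines a single automorphism $\pi$. Applying $\pi^{-1}$ to all values gives a solution of the old system.

Finally, eliminate equalities by merging variables, and add unused variables to reach exactly $s^Cn$. ∎

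Now suppose that CSP($\Gamma$) has a protocol of cost $O(\mathrm{NRD}(N)/N^\varepsilon)$ on $N$ variables. Choose $\kappa$ with $\kappa\varepsilon>Cr$, and run the protocol on the instance of Lemma 5. By Lemma 4, $m\to\infty$ and the cost is
$$O\big((2s^C)^r\,(m+1)\,s^{-\kappa\varepsilon}\big)=o(m).$$
For large $s$, Alice thus decides whether some $x_i\in L$ while sending fewer than $m$ bits. Her bits determine the transcript, so there are at most $2^m$ transcripts.

We finish with the covering argument of Fortnow and Santhanam [8], in the form used in [6]. Say that a transcript *covers* $x$ if it arises from a rejected tuple containing $x$.

Let $W$ be a nonempty set of no-instances of length $s$. Some transcript arises from at least $(|W|/2)^m$ tuples in $W^m$. These tuples involve at least $|W|/2$ distinct strings, so this transcript covers at least half of $W$. By repetition, at most $s+1$ transcripts cover all no-instances of length $s$. Add them to the advice, including the parts of Bob's replies that Alice has time to read.

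To certify that $x\notin L$, guess an $m$-tuple containing $x$ and one of the advice transcripts. Simulate Alice, and check that she follows this transcript and rejects. Every no-instance has such a certificate. Conversely, a simulation that passes the check is a genuine run of the protocol, so every string in the tuple is a no-instance.

Hence $L\in$ coNP/poly. ∎

**Remark.** On larger domains, NP-hardness alone does not suffice for part (b). Take ternary OR on one two-element set and 1-in-3 on a disjoint two-element set. The non-redundancy is $\Omega(n^3)$. However, an instance with a variable in both kinds of constraint is unsatisfiable. In any other instance the OR constraints can be dropped, and Gaussian elimination leaves $O(n)$ constraints.

## 5. Proof of Theorem 2

### 5.1 Gadgets and switches

A *gadget* is a pair $(Q,Y)$, where $Y$ is an ordered set of *terminals* in the graph $Q$ and $Q-Y\in\mathcal F$. It defines the relation $\mathrm{Ext}(Q,Y)$. An edge between two terminals defines $\ne$.

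Let $\Gamma$ be a finite set of relations defined by gadgets, and consider an instance of CSP($\Gamma$) on a set $X$ of $k>q$ variables. For each constraint, attach a fresh copy of its gadget to the corresponding vertices of $X$. The resulting graph $G$ has $G-X\in\mathcal F$, and $\mathrm{Ext}(G,X)$ is the solution set of the instance. If repeated variables create a loop, the instance is unsatisfiable, and we use the complete graph on $X$ instead. We call this construction *gluing*.

A *$d$-switch* on $H$ consists of a set $B_0$ of bans and triples $(v_i,a_i,b_i)$ for $i\in[d]$, with $a_i\ne b_i$. We require that, for $y\in\prod_i\{a_i,b_i\}$,
$$B_0\cup\{(v_i,y_i):i\in[d]\}\text{ blocks }H\iff y=(a_1,\dots,a_d).$$
The vertices $v_i$ need not be distinct.

**Lemma 6.** If some $H\in\mathcal F$ has a $d$-switch, then the coloring problem has no protocol of cost $O(k^{d-\varepsilon})$, unless NP ⊆ coNP/poly.

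*Proof.* Add terminals $y_1,\dots,y_d,z_1,\dots,z_q$ to $H$. Join $y_i$ to $v_i$, and join $z_a$ to every $v$ with $(v,a)\in B_0$. Let $R$ be the relation defined by this gadget. Then $\Gamma=\{\ne,R\}$ is a projective core.

Take variables $z_1,\dots,z_q$ and $d$ disjoint groups of $\lfloor(n-q)/d\rfloor$ further variables. Impose $R$ on every transversal of the groups, together with $z_1,\dots,z_q$.

This instance is non-redundant. Given a transversal, set $z_a=a$ for all $a$, give its variable in group $i$ the value $a_i$, and give the rest of that group the value $b_i$. Exactly the constraint of this transversal fails.

So $\mathrm{NRD}_\Gamma(n)=\Omega(n^d)$. Now apply gluing and Theorem 1(b). ∎

### 5.2 The case $h=\infty$

Let $B$ be a minimal blocking set of $H$. Each ban in $B$ has a *private coloring*: a proper coloring of $H$ that violates this ban and no other ban in $B$.

Fix $d\ge2$. By the pigeonhole principle and Ramsey's theorem, any sufficiently large subset of $B$ contains bans $(v_1,a),\dots,(v_d,a)$ whose private colorings $\varphi_1,\dots,\varphi_d$ satisfy
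$$\varphi_i(v_j)=\alpha\quad(i<j),\qquad\varphi_i(v_j)=\beta\quad(i>j)\tag{2}$$
for some colors $\alpha,\beta\ne a$.

Since $q\ge3$, we can choose a color $b\notin\{a,\alpha\}$. Let $B_0$ consist of the other bans in $B$. We claim that $B_0$ and the triples $(v_i,a,b)$ form a $d$-switch.

If every $y_i$ equals $a$, we recover $B$, which blocks $H$. Otherwise let $i$ be least with $y_i=b$. The coloring $\varphi_i$ violates no ban in $B_0$. It also violates none of the bans $(v_j,y_j)$:

* for $j<i$, we have $\varphi_i(v_j)=\beta\ne a=y_j$;
* for $j=i$, we have $\varphi_i(v_i)=a\ne b=y_i$;
* for $j>i$, we have $\varphi_i(v_j)=\alpha\notin\{a,b\}$.

Thus $h=\infty$ gives $d$-switches for arbitrarily large $d$. Lemma 6 proves Theorem 2(a).

### 5.3 The case $h<\infty$

We have not assumed that coloring is tractable on $\mathcal F$. This follows from a local-consistency argument in the spirit of Feder and Vardi [7].

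**Lemma 7.** If $h<\infty$, then list $q$-coloring is solvable in polynomial time on $\mathcal F$.

*Proof.* Given $H\in\mathcal F$ with lists, consider the proper list-respecting partial colorings of at most $h+1$ vertices. By repeated deletion, compute in polynomial time the largest family $\mathcal P$ of them with these two properties:

* $\mathcal P$ is closed under restriction;
* every member defined on at most $h$ vertices extends within $\mathcal P$ to any further vertex.

If $H$ is list-colorable, then $\mathcal P\ne\emptyset$. For the converse, we prove the following claim by induction on $|Z|$.

*For every $Z\subseteq V(H)$ and every $\psi\in\mathcal P$ whose domain is disjoint from $Z$, the coloring $\psi$ extends to $Z$ as a proper list coloring.*

The case $Z=\emptyset$ is trivial. Suppose the claim fails for a nonempty $Z$ and some $\psi$. Then the bans imposed by the lists and by the $\psi$-colored neighbors block $H[Z]$. Since $H[Z]\in\mathcal F$, some set of at most $h$ of these bans already blocks it.

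Restrict $\psi$ to at most $h$ vertices that account for the chosen bans not coming from lists. Extend this restriction within $\mathcal P$ to some $v\in Z$. By induction, extend it further to $Z\setminus\{v\}$. The resulting coloring of $Z$ violates none of the chosen bans, a contradiction.

If $\mathcal P\ne\emptyset$, it contains the empty coloring. The claim with $Z=V(H)$ then shows that $H$ is list-colorable. ∎

Note that $h\ge q$, because $K_1\in\mathcal F$. Let $\Gamma_{\mathcal F}$ consist of all relations of arity between $1$ and $h$ that are defined by gadgets. This is a *finite* language containing $\ne$, so it is a projective core. Fix one gadget for each of its relations.

Let $(G,X)$ be an instance. If $k\le q$, we solve it directly using Lemma 7, so assume $k>q$. For $Y\subseteq X$, put $G_Y=G-(X\setminus Y)$. We claim that
$$c\in\mathrm{Ext}(G,X)\iff c|_Y\in\mathrm{Ext}(G_Y,Y)\ \text{ for all }Y\subseteq X\text{ with }1\le|Y|\le h.\tag{3}$$

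The forward implication is clear. If $c$ does not extend, then either an edge inside $X$ is monochromatic, or the bans induced by $c$ block $G-X$. In the second case, at most $h$ of these bans suffice. In both cases at most $h$ vertices of $X$ witness the failure. This proves (3).

By Lemma 7, the relations in (3) can be computed in polynomial time. We obtain an instance of CSP($\Gamma_{\mathcal F}$) on $X$ with $O(k^h)$ constraints and solution set $\mathrm{Ext}(G,X)$. Gluing the fixed gadgets gives a kernel with $O(k^h)$ vertices and edges.

Moreover, (3) and gluing reduce the two problems to each other while preserving both the parameter and the solution set. Hence $J(k)=I(k)$ for the language $\Gamma_{\mathcal F}$ whenever $k>q$. The protocol bounds now follow from Section 3, Theorem 1(b) and Lemma 4. This proves Theorem 2. ∎

## 6. Proof of Theorem 3

### 6.1 Obstructions with the smallest lists

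Given a tree with a proper edge coloring, its *edge lists* assign to each vertex the set of colors on its incident edges. We use two facts about them.

* The tree is not colorable from these lists. In a list coloring, each vertex would select an incident edge. There are more vertices than edges, so two adjacent vertices would select the same edge.
* The lists determine the edge coloring. This follows by repeatedly removing a leaf.

**Lemma 8.** A minimal list obstruction $(H,L)$ on $p$ vertices satisfies $\sum_v|L(v)|\ge2p-2$. If equality holds, then $L$ consists of the edge lists of a properly edge-colored spanning tree of $H$.

*Proof.* We use induction on $p$. If $p=1$, the only list is empty and the claim holds.

Let $p\ge2$. By minimality, no list is empty. If all lists have at least two colors, the inequality is strict. Otherwise $L(v)=\{a\}$ for some $v$. Delete $v$ and remove $a$ from the lists of its neighbors. The result $(H-v,L')$ is again a minimal list obstruction.

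At least one list has shrunk, since $H-v$ is $L$-colorable. Hence
$$\sum|L|\ge2+\sum|L'|\ge2p-2.$$
If equality holds, then exactly one neighbor $u$ lost $a$, and $L'$ comes from a spanning tree of $H-v$. Add the edge $uv$ with color $a$ to that tree. ∎

### 6.2 The kernel

We use the polynomial method of [15], with determinants as in [12]. The new step is to combine determinants along a tree, over a field whose characteristic divides $q$.

Let $\mathbb F$ be a prime field of such characteristic. Encode color $a$ by the unit vector $\mathbf e_a\in\mathbb F^q$. Let $W$ be the hyperplane of vectors with coordinate sum zero, also after extending scalars. By the choice of $\mathbb F$, the all-ones vector $\mathbf 1$ lies in $W$.

For each $z\in X$, introduce a vector $x_z=\mathbf e_q+y_z$, where $y_z\in W$ is given by $q-1$ free variables. Every coloring of $X$ specifies values for these variables. We form two kinds of polynomials, each with a gadget of constant size.

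**Type 1.** Choose $P\subseteq V(G-X)$ with $|P|\le t$. Choose at most $\Delta$ triples $(v_i,z_i,a_i)$ such that each $v_iz_i$ is an edge from $P$ to $X$ and the bans $(v_i,a_i)$ block $G[P]$. The polynomial is $\prod_i x_{z_i}[a_i]$. Its gadget is $G[P]$ with the chosen edges to $X$.

**Type 2.** Choose a $t$-vertex tree $T$ in $G-X$ of maximum degree at most $q$. For each $v\in V(T)$, choose a set $S_v$ of $q-\deg_T(v)$ neighbors of $v$ in $X$. With arbitrary fixed column orders, the polynomial is
$$f=\sum_{\gamma:E(T)\to[q]}\ \prod_{v\in V(T)}\det\big((x_z)_{z\in S_v},\,(\mathbf e_{\gamma(e)})_{e\ni v}\big).$$
Its gadget is $G[V(T)]$ with the chosen edges to $X$.

Evaluate $f$ at a coloring $c$ of $X$. The term for $\gamma$ is nonzero exactly when $\gamma$ is proper and has the edge lists $[q]\setminus c(S_v)$. There is at most one such $\gamma$. So $f(c)\ne0$ exactly when one exists, and in that case $c$ does not extend to the gadget.

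**Claim.** $\deg f\le\Delta$.

*Proof.* The degree is at most $\sum_v|S_v|=qt-2(t-1)=\Delta+1$. The homogeneous part of degree $\Delta+1$ is obtained by replacing every $x_z$ by $y_z$. Make this replacement and root $T$.

For a non-root vertex $v$, fix the color of its parent edge to be $a$. Let $\mu_v[a]$ be the product of the determinants in the subtree of $v$, summed over all colorings of the edges of that subtree. By multilinearity,
$$\mu_v[a]=\pm\det\big((y_z)_{z\in S_v},\,(\mu_u)_{u\text{ child of }v},\,\mathbf e_a\big),$$
with a sign independent of $a$.

We show by induction from the leaves that $\mu_v$ is a multiple of $\mathbf 1$, and hence lies in $W$. By the induction hypothesis, the first $q-1$ columns lie in $W$. So does $\mathbf e_a-\mathbf e_{a'}$. Since $\dim W=q-1$, we get $\mu_v[a]-\mu_v[a']=0$.

At the root, the entire sum is, up to sign, the determinant of $q$ vectors in $W$. It is therefore zero. ∎

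For both types, a nonzero value at $c$ implies that $c$ does not extend to the corresponding gadget.

Conversely, suppose that a proper coloring $c$ of $G[X]$ does not extend to $G$. The lists $[q]\setminus c(N(v)\cap X)$ on $G-X$ then contain a minimal obstruction on $p\le t$ vertices. By Lemma 8, this obstruction has at most $(q-2)p+2$ bans. There are two cases.

* If it has at most $\Delta$ bans, some polynomial of type 1 is nonzero at $c$.
* Otherwise $p=t$ and equality holds in Lemma 8. Then some polynomial of type 2 is nonzero at $c$.

We have formed polynomially many polynomials, all of degree at most $\Delta$ in $(q-1)k$ variables. By Gaussian elimination, select $O(k^\Delta)$ of them that span the rest. Let $G'$ consist of $G[X]$ and a fresh copy of each selected gadget, attached to $X$. Then $G'-X\in\mathcal F$. Since $\Delta\ge2$, the graph $G'$ has $O(k^\Delta)$ vertices and edges.

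If $c$ extends to $G$, it extends to every gadget and hence to $G'$. If $c$ extends to $G'$, the selected polynomials vanish at $c$. Then all the polynomials vanish, so $c$ extends to $G$. Thus $(G',X)$ is the required kernel.

### 6.3 The lower bound

Properly color the edges of the path $v_1\dots v_t$, giving $v_iv_{i+1}$ the color $c_i$. At each vertex, ban all colors outside its edge list. These $\Delta+1$ bans block the path.

Keep one ban $(v_1,a_0)$ fixed. Give every other ban at $v_1$ the alternative color $a_0$. For $i>1$, give every ban at $v_i$ the alternative color $c_{i-1}$. We verify that this is a $\Delta$-switch.

Switch any nonempty set of these bans to their alternatives. Every vertex $v$ still has at least $\deg(v)$ allowed colors. Let $v_i$ be the first vertex with a switched ban.

Color $v_j$ with $c_j$ for all $j<i$. Then color $v_t,\dots,v_{i+1}$ greedily in this order. This is possible because each still has an uncolored neighbor at its turn. It remains to color $v_i$.

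* If $i=1$, the color $a_0$ is banned at least twice, so $v_1$ has at least $\deg(v_1)+1$ allowed colors.
* If $i>1$, the color $c_{i-1}$ of its predecessor is already banned at $v_i$. So its neighbors exclude at most $\deg(v_i)-1$ allowed colors.

In both cases a color is available. Lemma 6 completes the proof of Theorem 3. ∎

## 7. Polynomial kernels with unbounded obstructions

**Proposition 9.** There is an admissible class $\mathcal F$ with $h_3(\mathcal F)<\infty$ that contains arbitrarily large minimal list obstructions for $q=3$.

*Proof.* Take a finite set of points on a circle of circumference 1 and a number $\theta\in[1/4,1/3)$. Join two points when their distance is at least $\theta$. Let $\mathcal F$ consist of all disjoint unions of such graphs. Since $\theta<1/3$, a set of points is independent exactly when it lies in a half-open arc of length $\theta$.

Take $3m+1$ equally spaced points with $\theta=m/(3m+1)$. Independent sets have at most $m$ points, so the graph is not 3-colorable. Deleting any point leaves three independent runs of $m$ points. With full lists, these are arbitrarily large minimal obstructions.

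Now suppose that $h_3(\mathcal F)=\infty$. A minimal blocking set lies within one component, so the graphs on a single circle have arbitrarily large minimal blocking sets. For each private coloring, enclose each color class in a half-open arc of length $\theta$.

Fix a sufficiently small constant $\delta$, and let "near" mean within $O(\delta)$. By the pigeonhole principle and Section 5.2, we find four bans $(v_i,a)$ satisfying (2) with two further properties:

* the vertices $v_1,\dots,v_4$ are near one another;
* for each color $c$, the arcs $A_c^i\supseteq\varphi_i^{-1}(c)$ are shifts of one another by less than $\delta$.

By (2), neither $\alpha$ nor $\beta$ is banned at $v_2$ or $v_3$. Put $U_i=A^i_\alpha\cup A^i_\beta$. For $i=2,3$ we have $v_i\notin U_i$, since otherwise recoloring $v_i$ in $\varphi_i$ would avoid all bans. Therefore
$$v_2\in A^3_\beta\setminus U_2,\qquad v_3\in A^2_\alpha\setminus U_3.\tag{4}$$

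So both the $\alpha$-arcs and the $\beta$-arcs have an endpoint near $v_2$. They extend from there in opposite directions. Otherwise $U_2$ and $U_3$ would be nested in a neighborhood containing $v_2$ and $v_3$, contrary to (4). In particular, $a,\alpha,\beta$ are the three distinct colors.

Place $v_2$ at $0$, with the $\beta$-arcs near $[0,\theta]$ and the $\alpha$-arcs near $[-\theta,0]$. The $a$-arcs have length $\theta$ and come near $0$, so in one of the two directions they reach at most $\theta/2+O(\delta)$. By the symmetry exchanging $(2,\beta)$ with $(3,\alpha)$, we may assume that this is the direction of the $\beta$-arcs.

The set $A^2_\beta\setminus A^3_\beta$ lies near $\theta$, so it misses $A^3_\alpha$ and $A^3_a$ as well as $A^3_\beta$. These three arcs cover all vertices, so this set contains no vertex. Hence
$$\varphi_2^{-1}(\beta)\cup\{v_2\}\subseteq A^3_\beta.$$
Recoloring $v_2$ with $\beta$ in $\varphi_2$ now gives a proper coloring that avoids all bans, a contradiction. ∎

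By Theorem 2, 3-Coloring on $\mathcal F+k\mathrm v$ graphs has a polynomial kernel for this class, although the criterion of Jansen and Kratsch does not apply to it.
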